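\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Rz}{\mathcal R}
\newcommand{\D}{\dot\Delta}
\newcommand{\prt}{\partial}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Existence and breakdown for SQG]{Non-decaying solutions to the SQG equation: existence in a critical space and breakdown in finite time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove short-time existence and uniqueness for the inviscid surface quasi-geostrophic equation for every datum in $\dot B^1_{\infty,1}(\R^2)$. The datum need not decay or be bounded, and no bound on the initial velocity is assumed. This covers all of $C^r$ for $r>1$ and all of $H^s_{ul}$ for real $s>2$. We then show that these solutions need not be global. There is a compactly supported datum, smooth away from the origin, whose gradient has modulus of continuity $\exp(-|\log r|^\gamma)$ for some $\gamma>0$, and whose solution breaks down in finite time. There is no force and no boundary.
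\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
The inviscid surface quasi-geostrophic equation on the plane is
\[
(SQG)\qquad \prt_t\theta+u\cdot\nabla\theta=0,\qquad u=\Rz\theta:=\nabla^\perp(-\Delta)^{-1/2}\theta,\qquad \theta|_{t=0}=\theta^0 .
\]
The operator $\Rz$ is convolution with $K=\nabla^\perp\Phi$, where $\Phi(x)=(2\pi|x|)^{-1}$. Since $K$ is not integrable at infinity, $\Rz\theta$ has no direct meaning when $\theta$ fails to decay.

Ambrose, Cozzi, Erickson, and Kelliher \cite{ACEK} replaced the constitutive law by the identity
\begin{equation}\label{serfati}
u(t)=u^0+(\chi\Phi)*\nabla^\perp(\theta(t)-\theta^0)-\int_0^t\sum_i\prt_i\nabla^\perp((1-\chi)\Phi)*(\theta u_i),
\end{equation}
modeled on one of Serfati \cite{Serfati}. Here $\chi$ is a radial cutoff function. They obtained a unique solution for a short time when $\theta^0$ lies in $C^r$ with $r>1$, or in $H^s_{ul}$ with $s\ge3$ an integer, provided that $u^0$ lies in the same space. The proviso is a real restriction: for the front $\theta^0=\tanh x_1$, the velocity grows like $\log|x_1|$.

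We remove the hypothesis on $u^0$, reach all real $s>2$, and enlarge the class of data to a scale-invariant one. We then prove that in this class the restriction to short times cannot be removed.

\subsection{Main results}
Let $X$ be the space $\dot B^1_{\infty,1}(\R^2)$, realized as a space of $C^1$ functions (see Section \ref{S:spaces}). It contains $C^r$ for $r>1$ and $H^s_{ul}$ for $s>2$. It also contains unbounded functions, such as $(1+|x|^2)^{\beta/2}$ for $\beta<1$. For $\theta\in X$ the matrix $\nabla\Rz\theta$ is well defined, although $\Rz\theta$ need not be.

A \emph{solution} on $[0,T]$ is a pair $(\theta,u)$ of continuous functions on $[0,T]\times\R^2$ such that $\theta(t)$ is bounded in $X$, $\nabla u(t)=\nabla\Rz\theta(t)$, and $\prt_t\theta+u\cdot\nabla\theta=0$ in distributions. If $\xi\in C^1([0,T])$ and $\xi(0)=0$, then
\begin{equation}\label{transl}
\theta(t,x-\xi(t)),\qquad u(t,x-\xi(t))+\dot\xi(t)
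\end{equation}
is another solution with the same $\theta^0$. We call it a \emph{translate}.

\begin{theorem}\label{T:exist}
Let $\theta^0\in X$.
\begin{enumerate}
\item There is a solution on a maximal interval $[0,T^*)$, with $T^*\ge c/\|\theta^0\|_X$. It is unique up to translation. If $T^*<\infty$, then $\int_0^{T^*}\|\nabla u\|_{L^\infty}\,dt=\infty$.
\item If $\theta^0\in C^r$ with $r>1$, or $\theta^0\in H^s_{ul}$ with real $s>2$, then $\theta$ is bounded in the same space on $[0,T]$ for every $T<T^*$.
\item If $\theta^0$ is bounded and $\nabla u^0=\nabla\Rz\theta^0$, then exactly one translate satisfies \eqref{serfati}. If $u^0$ is bounded too, then so is $u$ on each $[0,T]$, and in the setting of (2) it is bounded in the same space as $\theta$.
\end{enumerate}
\end{theorem}

This contains Theorem 1.1 of \cite{ACEK}; the time regularity stated there follows from these bounds, the equation, and interpolation.

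\begin{theorem}\label{T:blow}
There are $\gamma>0$ and a compactly supported $\theta^0\in X\cap C^\infty(\R^2\setminus\{0\})$ with
\begin{equation}\label{modulus}
|\nabla\theta^0(x)-\nabla\theta^0(x')|\le C\exp\big(-\big|\log|x-x'|\big|^\gamma\big),\qquad |x-x'|\le1,
\end{equation}
for which $T^*\le1$. Moreover, $(SQG)$ has no weak solution in $L^\infty(0,1;W^{1,\infty}\cap L^2)$ with this datum.
\end{theorem}

The modulus in \eqref{modulus} is smaller than every power of $1/|\log|x-x'||$, but it is not a H\"older modulus, since our $\gamma$ is small. We do not settle whether solutions with data in $C^r$, $r>1$, or with smooth data can break down.

The datum in Theorem \ref{T:blow} is a sum of layers. Each is concentrated much closer to the origin than its predecessors, and so sees them as a linear flow. If that flow stretches some direction by a large factor, then a shear profile aligned with this direction needs only a tiny initial gradient. Such a shear, however, only pushes along the direction that is already stretched.

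To create new stretching, we give each layer two parts. A pair of thin fronts becomes unstable and amplifies a seed into a weak stationary wave. Distant strong fronts create a large shear at the origin while leaving the thin fronts almost undisturbed. The wave and the shear together make the origin a hyperbolic point. The resulting stretching is far larger than any power of the gradients in the flow, and this pays for the next layer.

\subsection{Prior work}
Wu \cite{Wu} solved $(SQG)$ in $C^r\cap L^q$, and \cite{ACEK} dropped the integrability assumption. The approach of \cite{ACEK} has since been extended to generalized SQG equations \cite{Radke}, to the dissipative equation \cite{AACK1}, and to weak solutions \cite{AACK2}. The last of these assumes a uniformly local bound on the velocity and discusses the translations \eqref{transl}. For the Euler equations, critical spaces and growing data are treated in \cite{PP,CW,CK}. One cannot expect Theorem \ref{T:exist}(2) to hold at $s=2$, because $H^2$ regularity can be lost instantly \cite{CM,JK}. Our a priori estimate is of a standard kind, and we organize it with Tao's frequency envelopes \cite{Tao}.

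The question of singularities for $(SQG)$ goes back to Constantin, Majda, and Tabak \cite{CMT}. Blow-up is known for certain solutions of infinite energy with unbounded gradient \cite{CC,HQSW}, for less singular equations in the presence of a boundary \cite{Zlatos}, and for forced generalized SQG equations \cite{CDLM}. We know of no earlier example for unforced $(SQG)$ on the plane in a class where local existence and uniqueness hold.

Building a singularity from nested layers is the method of C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}; see also \cite{CMZZ}. It has recently given unforced blow-up from smooth data for the Euler \cite{OpenAI} and porous media \cite{Zheng} equations. As in those two works, all our layers are present at time zero and carry small seeds. The instability of two SQG fronts is classical \cite{Juckes,HSZ}, and a cascade of filament instabilities was observed numerically by Scott and Dritschel \cite{SD}. Our passage from linear to nonlinear instability is in the spirit of Bardos, Guo, and Strauss \cite{BGS}. The new ingredient is the layer of Section \ref{S:layer}.

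\subsection{Organization of the paper}
Section \ref{S:prelim} contains the definitions and the basic estimate. We prove Theorem \ref{T:exist} in Section \ref{S:exist}. In Section \ref{S:layer} we construct one layer in a prescribed linear flow, and in Section \ref{S:blow} we iterate the construction to prove Theorem \ref{T:blow}.

\section{Definitions and preliminary lemmas}\label{S:prelim}

We write $\nabla^\perp=(-\prt_2,\prt_1)$ and $(\nabla u)_{ij}=\prt_ju_i$. The ball of radius $R$ about the origin is $B(R)$. In one or two dimensions, $\chi$ is a smooth radial function with values in $[0,1]$, equal to $1$ on $B(1)$ and supported in $B(2)$.

\subsection{Function spaces}\label{S:spaces}
Let $\D_j$, $j\in\Z$, be homogeneous Littlewood--Paley operators with symbols supported in $\frac352^j\le|\xi|\le\frac532^j$. Set
\[
b_j(f)=2^j\|\D_jf\|_{L^\infty},\qquad \|f\|_X=\sum_jb_j(f),\qquad [f]_r=\sup_j2^{(r-1)j}b_j(f).
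\]
The space $X$ consists of the Lipschitz functions with $\|f\|_X<\infty$ and $\nabla f=\sum_j\nabla\D_jf$. For these we define $\nabla\Rz f=\sum_j\nabla\Rz\D_jf$. The norms of $C^r$ and $H^s_{ul}$ are $\|f\|_{L^\infty}+[f]_r$ and $\sup_x\|\chi(\cdot-x)f\|_{H^s}$. For $s>2$ we have $H^s_{ul}\subset C^{s-1}\subset X$. By Bernstein's inequalities,
\begin{equation}\label{interp}
N(f):=\|\nabla f\|_{L^\infty}+\|\nabla\Rz f\|_{L^\infty}\le C\|f\|_X,\qquad \|f\|_X\le C\|f\|_{L^2}^{1/2}[f]_3^{1/2}.
\end{equation}
An \emph{envelope} for $f$ is a summable sequence with $b_j(f)\le c_j\le2^{|j-k|/2}c_k$ for all $j,k$. Every $f\in X$ has one, namely $c_j=\sum_k2^{-|j-k|/2}b_k(f)$.

\subsection{A priori estimates}
We use the classical fact that a datum in $\bigcap_mH^m$ has a unique smooth solution with $u=\Rz\theta$, which continues as long as $\int N(\theta)\,dt$ is finite \cite{CMT}.

\begin{lemma}\label{L:prop}
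Let $(\theta,u)$ be a solution and let $I(t)=\int_0^tN(\theta)$. Then
\[
\|\theta(t)\|_X\le e^{CI(t)}\|\theta^0\|_X,\qquad [\theta(t)]_r\le e^{CI(t)}[\theta^0]_r\quad(r>1).
\]
If $(c_j)$ is an envelope for $\theta^0$, then $(e^{CI(t)}c_j)$ is an envelope for $\theta(t)$.
\end{lemma}

\begin{proof}
For fixed $j$, write $f^>=\sum_{k\ge j-3}\D_kf$ and $f^<=f-f^>$. Then
\[
(\prt_t+u\cdot\nabla)\D_j\theta=[u^<,\D_j]\cdot\nabla\theta+u^>\cdot\nabla\D_j\theta-\D_j(u^>\cdot\nabla\theta).
\]
Only the blocks $\D_k\theta$ with $|k-j|\le2$ enter the commutator, so it is at most $C2^{-j}N\sum_{|k-j|\le2}b_k$. The other two terms are at most $CN\|u^>\|_{L^\infty}\le CN\sum_{k\ge j-3}2^{-k}b_k$. Integrating along trajectories gives
\[
b_j(t)\le b_j(0)+C\int_0^tN\,(\mathcal Kb)_j,\qquad(\mathcal Kb)_j:=\sum_{k\ge j-3}2^{j-k}b_k .
\]
The operator $\mathcal K$ is positive and bounded on $\ell^1$, so iteration gives $b(t)\le e^{CI(t)\mathcal K}b(0)$. Finally, $\mathcal Kc\le Cc$ if $c$ is an envelope or if $c_j=2^{(1-r)j}$.
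\end{proof}

\section{Existence of solutions to $(SQG)$ in $X$}\label{S:exist}

\begin{proof}[\textbf{Proof of Theorem \ref{T:exist}}]\

\step{Approximating sequence.}
Let $(c_j)$ be an envelope for $\theta^0$. Choose a Schwartz function $\varphi$ with $\varphi(0)=1$ and $\supp\hat\varphi\subset B(1)$, and set
\[
\theta^0_n=\varphi(4^{-n}\cdot)\sum_{|j|\le n}\D_j\theta^0 .
\]
These are Schwartz functions, $b_j(\theta_n^0)\le Cc_j$ for large $n$, and $\nabla\theta^0_n\to\nabla\theta^0$ locally uniformly. By Lemma \ref{L:prop} and \eqref{interp}, the smooth solutions $(\theta_n,u_n)$ exist up to time $T=c/\|\theta^0\|_X$ and have the common envelope $(Cc_j)$.

Translate them so that $u_n(t,0)=0$, and add constants so that $\theta_n(t,0)=\theta^0(0)$. Then $|\nabla\theta_n|\le C$ and $|\prt_t\theta_n|\le C|x|$, so a subsequence converges locally uniformly to some $\theta$. Each block $\D_j\theta_n$ converges locally uniformly as well. The envelope controls the tails of the series for $\nabla\theta_n$ and $\nabla u_n$, so these converge too, and the limit is a solution.

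Along any solution, $\|\nabla\theta(t)\|_{L^\infty}\le\|\nabla\theta^0\|_{L^\infty}\exp\int_0^t\|\nabla u\|_{L^\infty}$. With Lemma \ref{L:prop} this gives the continuation criterion.

\step{Uniqueness.}
Let $(\theta,u)$ and $(\tilde\theta,\tilde u)$ be solutions on $[0,T]$ with the same datum, and let $(c_j)$ be a common envelope for them. Constants in this step may depend on the two solutions. After translating, we may assume that $u(t)$ and $\tilde u(t)$ have mean zero on $B(1)$. The differences $\eta=\tilde\theta-\theta$ and $v=\tilde u-u$ satisfy
\begin{equation}\label{diff}
\prt_t\eta+\tilde u\cdot\nabla\eta+v\cdot\nabla\theta=0 .
\end{equation}
Define
\[
\|f\|_*=\sup_{R\ge1}R^{-2}\|f\|_{L^2(B(R))},\quad m_j=2^j\big\|(1+2^j|x|)^{-2}\D_j\eta\big\|_{L^\infty},\quad D=\|\eta\|_*+\sum_{j<0}m_j .
\]
The function $D(t)$ is bounded. For $j\le1$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{block}
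|\D_jf(x)|+2^{-j}|\nabla\D_jf(x)|\le C2^{-j}(1+2^j|x|)^2\|f\|_* .
\end{equation}

We first show that $\|v\|_*\le CD$. Let $R=2^J\ge1$ and $v'=\sum_{j\ge-J}\Rz\D_j\eta$. This operator is bounded on $L^2$, and its kernel is at most $CR^4|x|^{-6}$ for $|x|\ge R$. Hence $\|v'\|_{L^2(B(R))}\le CR^2\|\eta\|_*$. By the case $R=1$, and because $|\Rz\D_j\eta|\le C2^{-j}m_j$ on $B(1)$ for $j<0$, the mean of $v'$ on $B(1)$ is at most $CRD$. On $B(R)$ we have $|\nabla(v-v')|\le C\sum_{j<-J}m_j$. So $|v-v'|\le CRD$ on $B(R)$, and the claim follows.

Next, multiply \eqref{diff} by $\chi(x/R)\eta$ and integrate. Since $|\tilde u|\le CR$ on $B(2R)$, this gives $\|\eta(t)\|_*^2\le C\int_0^tD^2$.

Finally, let $j<0$. In the notation of the proof of Lemma \ref{L:prop},
\[
(\prt_t+\tilde u^<\cdot\nabla)\D_j\eta=[\tilde u^<,\D_j]\cdot\nabla\eta-\D_j(v\cdot\nabla\theta^<)-\D_j\dv(\tilde u^>\eta+\theta^>v).
\]
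The first two terms on the right involve only the blocks $\D_k\eta$ with $|k-j|\le2$. For the third we use \eqref{block} and $\|\tilde u^>\|_{L^\infty}+\|\theta^>\|_{L^\infty}\le C2^{-j}c_j$. Since $|\tilde u^<|\le C(2^{-j}+|x|)$, the weight $1+2^j|x|$ changes by a bounded factor along the flow of $\tilde u^<$. Therefore
\[
m_j(t)\le C\int_0^t\Big(\sum_{|k-j|\le2}m_k+c_jD\Big).
\]
Sum over $j<0$, noting that $m_0+m_1\le C\|\eta\|_*$. We obtain $D(t)^2\le C\int_0^tD^2$, so $\eta=0$ and $v=0$.

\step{Persistence of regularity.}
For $C^r$, use Lemma \ref{L:prop} and the conservation of $\|\theta\|_{L^\infty}$. If $\theta^0\in H^s_{ul}$, then the $\theta^0_n$ are bounded in $H^s_{ul}$, so it is enough to estimate smooth decaying solutions. Let $\xi(t)$ be a particle trajectory, and put
\[
f=\chi\,\theta(t,\cdot+\xi),\qquad w=\chi(\cdot/2)\big(u(t,\cdot+\xi)-u(t,\xi)\big).
\]
Then $\prt_tf+w\cdot\nabla f=\theta(t,\cdot+\xi)\,w\cdot\nabla\chi$ and $\|w\|_{W^{1,\infty}}\le CN(\theta)$. Split $\theta$ into a part near $\xi$ and a part far from it. The velocity of the first is controlled in $H^s$, and the velocity of the second has all derivatives $O(\|\theta\|_{L^\infty})$ on $\supp w$. Hence
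\begin{equation}\label{wloc}
\|w\|_{H^s}\le C\|\theta\|_{H^s_{ul}} .
\end{equation}
We use the Kato--Ponce inequalities \cite{KP}: with $J^s=(1-\Delta)^{s/2}$,
\begin{gather*}
\|[J^s,w]\cdot\nabla f\|_{L^2}\le C\big(\|\nabla w\|_{L^\infty}\|f\|_{H^s}+\|w\|_{H^s}\|\nabla f\|_{L^\infty}\big),\\
\|fg\|_{H^s}\le C\big(\|f\|_{L^\infty}\|g\|_{H^s}+\|g\|_{L^\infty}\|f\|_{H^s}\big).
\end{gather*}
They give $\frac d{dt}\|f\|_{H^s}\le C(N(\theta)+\|\theta\|_{L^\infty})\|\theta\|_{H^s_{ul}}$. Integrate, take the supremum over trajectories, and apply Gr\"onwall's lemma. The bound passes to the limit, and finitely many time steps cover any $[0,T]\subset[0,T^*)$.

\step{The Serfati identity.}
Let $\theta^0$ be bounded. Summing the blocks gives $|u(t,x)|\le C\log(2+|x|)$ on $[0,T]$. Put $\Rz_R\theta=(\chi(\cdot/R)\Phi)*\nabla^\perp\theta$. The operator $\nabla\Rz-\nabla\Rz_R$ has a kernel of $L^1$ norm $O(1/R)$, so $\nabla\Rz_R\theta\to\nabla u$ uniformly.

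Apply $\Rz_R-\Rz_1$ to $\prt_t\theta=-\dv(\theta u)$ and integrate in time. This shows that the right side of \eqref{serfati} equals $u^0+\lim_{R\to\infty}\Rz_R(\theta(t)-\theta^0)$, with locally uniform convergence. So
\[
e(t):=u(t)-u(0)-\lim_{R\to\infty}\Rz_R(\theta(t)-\theta^0)
\]
is continuous, is independent of $x$, and vanishes at $t=0$. The translation \eqref{transl} changes $e$ into $e+\dot\xi-\dot\xi(0)$ and $u(0)$ into $u(0)+\dot\xi(0)$. Hence exactly one $\xi$ gives $e=0$ and $u(0)=u^0$.

If $u^0$ is bounded, then \eqref{serfati} gives $|u(t)|\le C+C\int_0^t(1+|x|)^{-3}*|u|$. Iterating this inequality, starting from the logarithmic bound, shows that $u$ is bounded. Its remaining regularity follows from $\D_ju=\Rz\D_j\theta$ or from \eqref{wloc}.
\end{proof}

\section{An unstable layer in a linear flow}\label{S:layer}

Throughout this section, $A$ is large and $a=A^{100}$. We are given times $0\le t_c<T=t_c+A^{-5}\le1$ and a continuous matrix
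\[
B(t)=\begin{pmatrix}\dot\ell/\ell&B_{12}\\0&-\dot\ell/\ell\end{pmatrix},\qquad\ell>0,\quad|\dot\ell|\le A\ell,\quad|B_{12}|\le2A,
\]
on $[0,T]$, such that
\begin{equation}\label{ell}
\ell(t)\le e^{(t-t_c)/A}\ \text{ for }t\le t_c,\qquad\ell(t)\ge1+\frac{t-t_c}{2A}\ \text{ for }t\ge t_c .
\end{equation}
In particular, $\ell(t_c)=1$ and $e^{-A(T-t)}\le\ell(t)\le1+2A^{-4}$. We study
\begin{equation}\label{layer}
\prt_t\vartheta+(Bz+\Rz\vartheta)\cdot\nabla\vartheta=0,\qquad z\in\R^2,
\end{equation}
and we write $x=z_1/\ell$, $y=\ell z_2$. Every $\Theta\in C_c^\infty(\R)$ gives a solution $\Theta(y)$, with
\[
\Rz(\Theta(y))=U(y)e_1,\qquad U=\tfrac1\pi\log|\cdot|*\Theta' .
\]
A function of $z$ is called \emph{even} if it is invariant under $z\mapsto-z$.

\begin{prop}\label{P:layer}
There are absolute constants $n\ge8$ and $C$ such that the following holds for all large $A$, with $\delta=a^{-n}$. There are an even $\Theta\in C_c^\infty(\R)$ and even solutions $\vartheta_s=\Theta(y)+\phi_s$ of \eqref{layer} on $[0,T]$, for $0\le s\le1$, with $\phi_0=0$ and with these properties.
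\begin{enumerate}
\item $\Theta'$ and $\phi_s$ vanish unless $\frac12\le|y|\le A^C$. Also, $\|\Theta'\|_{L^\infty}+N(\vartheta_s)\le A^C$ and $\|\nabla\phi_s(0)\|_{L^\infty}\le e^{-A}$.
\item $\vartheta_s$ is smooth in $(s,z)$, and its derivatives of order at most three are bounded by $\exp(A^C)$.
\item $\sup_{z_2}|\nabla\vartheta_1(T,0,z_2)|\ge a$.
\item For $T-a^{-2}\le t\le T$, the $(1,2)$ entry of $\nabla\Rz\vartheta_1(t,0)$ is at least $\delta^{-2}/2$, and the $(2,1)$ entry is at least $\delta$.
\end{enumerate}
\end{prop}

In the proof, $C$ and $c$ denote positive constants \emph{independent of $n$}, while $C_n$ may depend on $n$. We fix $n$ at the end and take $A$ large in terms of $n$.

\subsection{The profile}
Fix an even $\rho\in C_c^\infty(-1,1)$ with $\rho\ge0$ and $\int\rho=1$. Let $d=\delta^{-2}$ and $p=2n+5$. We take $\Theta=\sum_{|j|\le p+1}\Theta_j$, where $\Theta_j(-\infty)=0$ and
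\[
\Theta_0'=\pi a^2\big[\rho(a(y-1))-\rho(a(y+1))\big],\qquad\Theta_j'=\pi a_j\rho(y-jd),\quad a_{-j}=-a_j\quad(j\ne0).
\]
Thus $\Theta_0$ is a pair of thin fronts, and every other $\Theta_j$ is a single monotone front. Set
\[
I_0=\{\,||y|-1|\le2/a\,\},\qquad I_j=\{\,|y-jd|\le2\,\}\quad(j\ne0).
\]
For $|y|\le2$, the fronts with $j\neq0$ contribute to $U$ the amount
\[
U_{\rm far}(y)=-2\sum_{m\ge0}\frac{y^{2m+1}}{(2m+1)\,d^{2m+1}}\sum_{j=1}^{p+1}a_j\int\frac{\rho(y')\,dy'}{(j+y'/d)^{2m+1}} .
\]
For $0\le m\le p$, the matrix of integrals tends as $d\to\infty$ to the invertible Vandermonde matrix $(j^{-2m-1})$. So we may choose $|a_j|\le C_nd^{2p+2}$ in such a way that the terms with $m\le p$ add up to $d\,y(1-y^2)^p$. The remaining terms have $W^{4,\infty}(-2,2)$ norm at most $C_n/d$. Since $d\,a^{4-p}=a^{-1}$, we get
\begin{equation}\label{flat}
\|U_{\rm far}\|_{W^{4,\infty}(I_0)}\le1,\qquad U'(0)=d+O(a).
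\end{equation}

\subsection{Linear estimates}
Let $K_0$ be the modified Bessel function and $\gamma_E$ Euler's constant. The operator $\Lambda_\kappa^{-1}=(\kappa^2-\prt_y^2)^{-1/2}$ has kernel $\frac1\pi K_0(\kappa|y|)$. The function $K_0$ is positive and strictly decreasing, it decays exponentially together with its derivatives, and
\begin{equation}\label{K0}
|K_0(r)+\log(r/2)+\gamma_E|\le Cr\qquad(r>0).
\end{equation}
Define
\[
\omega(\kappa)=\log\kappa+\gamma_E,\qquad\nu(\kappa)=K_0(2\kappa).
\]
The function $\omega-\nu$ has positive derivative and exactly one zero, $\kappa_c$. Note that $\omega(\kappa_c)>0$.

All perturbations will have period $2\pi/\kappa_c$ in $x$. For such functions, $\|\cdot\|$ is the $L^2$ norm in $z$ over one period, divided by the square root of the period in $z_1$. The norms $\|\cdot\|_{H^m}$ are built from $\|\cdot\|$ and $z$-derivatives. The Sobolev and product inequalities hold with absolute constants, as one sees by passing to a multiple of the period that is comparable to $1$.

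Let $t_1=t_c+a^{-1/2}$. Put $\sigma=0$ on $[0,t_1)$, and
\[
\sigma=\frac{a\kappa_c}{\ell}\sqrt{\nu^2-\omega^2}\,\Big|_{\kappa=\kappa_c/\ell^2}\ \text{ on }[t_1,T],\qquad g(t)=\int_t^T\sigma .
\]
On $[t_1,T]$, $\sigma$ is comparable to $a\sqrt{\ell-1}$. So \eqref{ell} and $A=a^{0.01}$ give
\begin{equation}\label{rates}
a^{0.7}\le\sigma\le Ca\ \text{ on }[t_1,T],\qquad g(0)\ge a^{0.9},\qquad g(t)\ge a^{0.7}(T-t)\ \text{ on }[0,T].
\end{equation}
We measure the perturbation against the weight
\[
W(t)=\delta\exp\big(-\tfrac34g(t)-a^{0.6}(T-t)\big).
\]
It satisfies $\delta e^{-4g/5}\le W\le\delta e^{-3g/4}$, $W\ge e^{-Ca}$, and $\dot W\ge a^{0.6}W$.

\begin{lemma}\label{L:lin}
Consider, for $t'\le t$, periodic solutions of
\begin{equation}\label{lin}
\prt_t\phi+(Bz+\tilde U(t,y)e_1)\cdot\nabla\phi+\ell\,\Theta_j'(y)\,(\Rz\phi)_2=0 .
\end{equation}
\begin{enumerate}
\item If $j\ne0$ and $\tilde U$ is any real function, then $\|\phi(t)\|\le d^{C_n}e^A\|\phi(t')\|$.
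\item If $j=0$, $\tilde U=U$, and $\phi$ is even, then $\|\phi(t)\|\le a^Ce^{\frac98g(t')-g(t)}\|\phi(t')\|$.
\item For $j=0$ and $\tilde U=U$ there is a smooth even solution $\phi^L$, supported where $y\in\supp\Theta_0'$, with
\[
\|\phi^L\|\le a^CW,\qquad\|\phi^L(0)\|_{H^{20}}\le W(0),\qquad\prt_1(\Rz\phi^L)_2(t,0)\ge2\delta\ \text{ on }[T-a^{-2},T].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
A harmonic $f(t,y)e^{ikx}$ solves \eqref{lin} when
\begin{equation}\label{mode}
\prt_tf+\frac{ik}{\ell}\big(Vf+\Theta_j'\Lambda_\kappa^{-1}f\big)=0,\qquad V=\tilde U+\frac{B_{12}\,y}{\ell},\quad\kappa=\frac{|k|}{\ell^2}.
\end{equation}
The harmonic $k=0$ is constant in time, so let $k$ be a positive multiple of $\kappa_c$. Solutions of the form $f=\Theta_j'h$ are given by
\begin{equation}\label{heq}
\prt_th+\frac{ik}{\ell}\big(Vh+\Lambda_\kappa^{-1}(\Theta_j'h)\big)=0 .
\end{equation}
Let $\Pi(t,t')$ be the norm of the solution operator of \eqref{heq} in $L^2(|\Theta_j'|\,dy)$.

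A general solution of \eqref{mode} is $f=f_*+\Theta_j'h$, where $f_*=f(t')\exp(-ik\int_{t'}^tV/\ell)$, $h(t')=0$, and $h$ solves \eqref{heq} with source $-ik\ell^{-1}\Lambda_\kappa^{-1}f_*$. The operator $k\ell^{-1}\Lambda_\kappa^{-1}$ has norm at most $\ell\le2$ on $L^2$. Therefore
\begin{equation}\label{reduce}
\|f(t)\|_{L^2}\le\Big(1+2\|\Theta_j'\|_{L^\infty}\sup_{t'\le t''\le t}\Pi(t,t'')\Big)\|f(t')\|_{L^2}.
\end{equation}
Passing from $L^2(dy)$ to $\|\cdot\|$ costs a further factor $(\ell(t')/\ell(t))^{1/2}\le e^{A(t-t')}$.

Equation \eqref{heq} conserves $\int\Theta_j'|h|^2$. For $j\ne0$ the weight has one sign, so $\Pi=1$. This proves (1).

\step{The pair of thin fronts.}
Now let $j=0$ and $\tilde U=U$. Evenness means $h(-y)=-\overline{h(y)}$, and it is respected by the decomposition above. So we regard $h$ as an element of $L^2(\mu)$, with norm $|\cdot|_\mu$, where $d\mu=a\rho(a(y-1))\,dy$. With $\alpha=ka/\ell\le2a\kappa$, equation \eqref{heq} becomes $\prt_th=-i\alpha(\mathcal Dh+\mathcal C\bar h)$, where
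\begin{align*}
\mathcal Dh&=\Big(\int\log\frac{|y-y'|}{y+y'}\,d\mu(y')+\frac{U_{\rm far}+B_{12}y/\ell}{a}\Big)h+\int K_0(\kappa|y-y'|)h(y')\,d\mu(y'),\\
\mathcal C\bar h&=\int K_0(\kappa(y+y'))\overline{h(y')}\,d\mu(y').
\end{align*}
The operator $\mathcal D$ is self-adjoint. Write $h=h_0+h_\perp$ with $h_0=\int h\,d\mu$. We have $\kappa\ge\kappa_c/2$ and $1/\ell\le C\kappa$, so \eqref{flat} and \eqref{K0} give, uniformly on $\supp\mu$,
\[
\mathcal D1=-\omega+O(A\kappa/a),\qquad\mathcal C\bar h=\nu\bar h_0+O(\kappa e^{-\kappa}/a)\,|h|_\mu .
\]
Using the self-adjointness of $\mathcal D$ in each line, we obtain
\begin{align}
\dot h_0&=i\alpha(\omega h_0-\nu\bar h_0)+O(A\kappa^2)\,|h|_\mu,\label{h0}\\
\tfrac d{dt}|h|_\mu^2&=-2\alpha\nu\im h_0^2+O(1)\,|h|_\mu^2,\label{hall}\\
\tfrac d{dt}|h_\perp|_\mu&\le CA\kappa^2\,|h|_\mu .\label{hperp}
\end{align}

\step{The stable range.}
For $\kappa>\kappa_c$, set $\beta=\nu/\omega\in(0,1)$ and $\mathcal N=|h|_\mu^2-\beta\re h_0^2$. By \eqref{h0},
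\[
\tfrac d{dt}\re h_0^2=-2\alpha\omega\im h_0^2+O(A\kappa^2)|h|_\mu^2 ,
\]
so the leading terms in $\dot{\mathcal N}$ cancel. Since $\beta$ and $d\beta/d\kappa$ decay exponentially in $\kappa$, and $|\dot\kappa|\le2A\kappa$, we are left with
\[
|\dot{\mathcal N}|\le CA|h|_\mu^2,\qquad(1-\beta)|h|_\mu^2\le\mathcal N\le2|h|_\mu^2 .
\]
If $k\ge2\kappa_c$, then $1-\beta\ge c$ at all times, and $\Pi(t,t')\le Ce^{CA(t-t')}$.

From now on let $k=\kappa_c$. For $t\le t_c-a^{-1/2}$, \eqref{ell} gives $1-\beta\ge cA^{-1}a^{-1/2}$. For $|t-t_c|\le a^{-1/2}$, \eqref{hall} gives $|\frac d{dt}|h|_\mu|\le Ca|h|_\mu$. Hence, in either direction of time,
\begin{equation}\label{history}
|h(t)|_\mu\le a^{1/3}\exp\big(CA^2a^{1/2}\big)\,|h(t')|_\mu,\qquad t,t'\in[0,t_1].
\end{equation}

\step{The unstable range.}
On $[t_1,T]$, $\kappa$ is close to $\kappa_c$, and $\nu-\omega$ is comparable to $\ell-1\ge(2Aa^{1/2})^{-1}$. Put
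\[
\tau=\sqrt{\frac{\nu+\omega}{\nu-\omega}},\qquad\xi_\pm=\re h_0\mp\tau\im h_0,\qquad m=|\xi_-|+|h_\perp|_\mu .
\]
Then $1\le\tau\le a^{1/3}$, $|\dot\tau|\le CA^2a^{1/2}\tau$, and $|h|_\mu\le|\xi_+|+m\le C\tau|h|_\mu$. The leading part of \eqref{h0} reads $\dot\xi_\pm=\pm\sigma\xi_\pm$. So, with $\varepsilon=CA^2a^{1/2}\ll a^{0.6}\ll\sigma$,
\begin{equation}\label{cone}
|\dot\xi_+-\sigma\xi_+|\le\varepsilon(|\xi_+|+m),\qquad\dot m\le\varepsilon(|\xi_+|+m).
\end{equation}
Thus $|\xi_+|+m$ grows at rate at most $\sigma+2\varepsilon$. We combine this with \eqref{history}, noting that $A^2a^{1/2}\ll a^{0.6}(T-t_1)$. For every harmonic we get
\[
\Pi(t,t')\le a\exp\big(g(t')-g(t)+a^{0.6}(T-t')\big).
\]
Part (2) now follows from \eqref{reduce} and \eqref{rates}.

\step{The growing solution.}
Take the solution $h$ on $[0,T]$ with $m(t_1)=0$ and $\xi_+(t_1)>0$. By \eqref{cone}, the cone $m\le\xi_+/2$ is forward invariant. Inside it, $|\dot\xi_+-\sigma\xi_+|\le2\varepsilon\xi_+$ and $\re h_0\ge\xi_+/4$. Normalize so that $\xi_+(T)=\delta$. By \eqref{rates} and \eqref{history},
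\[
|h(t)|_\mu\le C\delta e^{-\frac9{10}g(t)}\ \text{ on }[0,T],\qquad\xi_+\ge\delta/2\ \text{ on }[T-a^{-2},T].
\]
Let $f=-\Theta_0'h$ and $\phi^L=2\re(fe^{ikx})$. Then $\|\phi^L\|\le a^CW$.

Because $\Lambda_\kappa^{-1}$ gains one derivative, differentiating \eqref{mode} gives
\[
\big|\tfrac d{dt}\|\prt_y^if\|_{L^2}\big|\le(de^A)^{C_n}\|f\|_{H^{i-1}(dy)},\qquad1\le i\le20 .
\]
At time $t_1$, $h$ is constant on each front. Integrating backward from $t_1$, by induction on $i$, we get
\[
\|\phi^L(0)\|_{H^{20}}\le(de^A)^{C_n}\delta e^{-\frac9{10}g(0)}\le W(0).
\]
Finally,
\[
\prt_1(\Rz\phi^L)_2(t,0)=-\frac{2k^2}{\ell^3}\re(\Lambda_\kappa^{-1}f)(0)=\frac{4ak^2}{\ell^3}\Big(K_0(\kappa)\re h_0+O(a^{-1})|h|_\mu\Big).
\]
On $[T-a^{-2},T]$ this is at least $ca\delta\ge2\delta$.
\end{proof}

\subsection{Nonlinear estimates}
The next lemma upgrades an $L^2$ bound to an $H^4$ bound with only a polynomial loss.

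\begin{lemma}\label{L:high}
Let $\phi$ be a smooth periodic solution, supported where $y\in I_j$, of
\begin{equation}\label{comp}
\prt_t\phi+(Bz+\tilde Ue_1+\Rz\phi+w)\cdot\nabla\phi+G\,(\Rz\phi+w)_2=0,\qquad G=\ell\,\Theta_j'(\ell z_2),
\end{equation}
where $\tilde U=\tilde U(t,z_2)$ and $\dv w=0$. Let $\mathcal P\ge A$ bound $\|\tilde U\|_{W^{4,\infty}(I_j)}$, $\|G\|_{H^4}$, $\|G\|_{W^{4,\infty}}$, and $\|\widehat{G'}\|_{L^1}$. Suppose that $\dot Y\ge a^{0.6}Y$ and
\[
\|\phi(0)\|_{H^4}\le Y(0),\qquad\|\phi\|_{H^4}\le1,\qquad\|\phi\|,\ \ \|\phi\|_{H^4}^2,\ \ \|w\|_{W^{4,\infty}(I_j)}\le Y .
\]
Then $\|\phi\|_{H^4}\le\mathcal P^CY$.
\end{lemma}

\begin{proof}
Let $E_{il}=\|\prt_1^i\prt_2^l\phi\|$, where $1\le m=i+l\le4$, and set $E_{i,-1}=0$. We claim that
\begin{equation}\label{tri}
\dot E_{il}\le CAE_{il}+C\mathcal P\big(E_{i+1,l-1}+\|\phi\|_{H^{m-1}}+Y\big).
\end{equation}
The diagonal of $B$ and the change of the period give the first term. The commutator of $\prt_1^i\prt_2^l$ with $(B_{12}z_2+\tilde U)\prt_1$ gives the next two. The quadratic term contributes $C\|\phi\|_{H^4}^2\le CY$, and the terms with $w$ contribute $C\mathcal PY$.

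There remains $GR_1\phi$, where $R_1=\prt_1(-\Delta)^{-1/2}$ is skew-adjoint. Put $f=\prt_1^i\prt_2^l\phi$. Up to terms bounded by $C\mathcal P\|\phi\|_{H^{m-1}}\|f\|$, its contribution to $\frac12\frac d{dt}\|f\|^2$ is $-\frac12\langle[G,R_1]f,f\rangle$. Since $\big|\xi/|\xi|-\xi'/|\xi'|\big|\le2|\xi-\xi'|/|\xi'|$, Young's inequality gives
\[
\|[G,R_1]f\|\le C\|\widehat{G'}\|_{L^1}\|\phi\|_{H^{m-1}} .
\]
This proves \eqref{tri}. Because $a^{0.6}\ge2CA$, the lemma follows by induction on $m$ and, for fixed $m$, on $l$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{P:layer}}]
Let $\vartheta_s=\Theta(y)+\phi_s$ solve \eqref{layer} with $\phi_s(0)=s\phi^L(0)$. By the usual energy method, a unique smooth periodic $\phi_s$ exists as long as its $H^4$ norm stays bounded. It is even and depends smoothly on $s$.

Write $\phi_s=\sum_j\phi^j$, where each $\Theta_j(y)+\phi^j$ is transported by $Bz+\Rz\vartheta_s$, with $\phi^0(0)=s\phi^L(0)$ and $\phi^j(0)=0$ for $j\ne0$. We make the bootstrap assumption
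\begin{equation}\label{boot}
\|\phi^0\|_{H^4}\le\delta^{-1/3}W,\qquad\|\phi^j\|_{H^4}\le e^{-\sqrt d}\quad(j\ne0).
\end{equation}

\step{The components are almost decoupled.}
Along trajectories, $|\dot y|\le C\delta^{2/3}\le1/a$. Hence $\phi^j$ is supported where $y\in I_j$.

The sets $I_j$ are at distance at least $d/4$ from one another in the variable $z_2$. Split $\sum_{i\ne j}\Rz\phi^i$ into its mean in $z_1$ and a remainder $w$. The mean is a horizontal shear with $W^{4,\infty}(I_j)$ norm at most $C\sum_{i\ne j}\|\phi^i\|$. The remainder contains only wave numbers of size at least $\kappa_c/2$. So the decay of $K_0$ gives $\|w\|_{W^{4,\infty}(I_j)}\le e^{-cd}$. Thus $\phi^j$ solves \eqref{comp}, with $\tilde U$ equal to $U$ plus this mean.

\step{The strong fronts.}
Let $j\ne0$ and $Y=\exp(-\frac32\sqrt d+a^{0.6}t)$. View \eqref{comp} as \eqref{lin} with a source. The source has norm at most $Ce^{-2\sqrt d}+d^{C_n}e^{-cd}$, so Lemma \ref{L:lin}(1) gives $\|\phi^j\|\le Y$. Lemma \ref{L:high}, with $\mathcal P=d^{C_n}$, then gives
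\[
\|\phi^j\|_{H^4}\le d^{C_n}Y\le\tfrac12e^{-\sqrt d}.
\]

\step{The thin fronts.}
The function $\phi^0-s\phi^L$ vanishes at $t=0$. It solves \eqref{lin}, with $j=0$ and $\tilde U=U$, with an even source of norm at most
\[
C\|\phi^0\|_{H^4}^2+C_na^Ce^{-\sqrt d}\le C\delta^{-2/3}W^2 .
\]
Since $g$ is nonincreasing, Lemma \ref{L:lin}(2) gives
\begin{equation}\label{close}
\|(\phi^0-s\phi^L)(t)\|\le a^C\delta^{4/3}\int_0^te^{\frac98g(t')-g(t)-\frac32g(t')}\,dt'\le a^C\delta^{1/3}W(t).
\end{equation}
In particular $\|\phi^0\|\le a^CW$. By \eqref{flat}, Lemma \ref{L:high} applies with $\mathcal P=a^C$, where $C$ is independent of $n$. It gives $\|\phi^0\|_{H^4}\le a^CW$.

We now fix $n$ so large that $a^C\delta^{1/3}\le a^{-1}$ for these constants $C$. Then both bounds in \eqref{boot} are improved, so they hold on $[0,T]$.

\step{Conclusion.}
Parts (1) and (3) follow from \eqref{boot}, from $W(0)\le\exp(-a^{0.8})$, and from the form of $\Theta$.

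For (2), differentiate the equation for $\phi_s$ in $z$ and $s$. In each $L^2$ energy estimate, the top-order terms have coefficients bounded by $A^C$, and the other terms contain factors that have already been estimated. Starting from $\|\phi^L(0)\|_{H^{20}}\le1$, finitely many applications of Gr\"onwall's lemma give bounds of the form $\exp(A^C)$.

For (4), a periodic function $f$ supported in $|z_2|\ge\frac14$ satisfies $|\nabla\Rz f(0)|\le C\|f\|$. So \eqref{boot} and \eqref{close} give $|\nabla\Rz(\phi_1-\phi^L)(t,0)|\le\delta$. The shear $U$ does not contribute to the $(2,1)$ entry, which is therefore at least $\delta$ by Lemma \ref{L:lin}(3). The $(1,2)$ entry is $\ell U'(0)+O(1)\ge d/2$ by \eqref{flat}.
\end{proof}

\section{Breakdown in finite time}\label{S:blow}

\subsection{Adding one layer}

\begin{definition}
A pair $(\theta^0,T)$ with $0<T\le1$ is \emph{$A$-admissible} if the following hold.
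\begin{itemize}
\item $\theta^0\in C_c^\infty(\R^2)$ is even, is constant on $B(e^{-A})$, and has $\|\theta^0\|_{W^{3,\infty}}\le e^A$.
\item The smooth solution exists on $[0,T]$, and $N(\theta(t))\le A$ there.
\end{itemize}
By evenness, $u(t,0)=0$. Let $M(t)=\nabla u(t,0)$, and let $\dot P=MP$ with $P(0)=I$. The \emph{stretch} of the pair is $L=\max_{t\le T}|P(t)|$, where $|\cdot|$ is the operator norm.
\end{definition}

\begin{prop}\label{P:step}
There is an absolute constant $q\ge2$ such that the following holds for all large $A$. Let $(\theta^0,T)$ be $A$-admissible, with stretch $L\ge e^{4/A}$. Then there are $T'\le T$ and $f\in C_c^\infty(B(e^{-A^2}))$ with
\[
\|f\|_{L^\infty}\le1,\qquad\|\nabla f\|_{L^\infty}\le A^qL^{-1/2},\qquad\|f\|_{W^{3,\infty}}\le\exp(A^q),
\]
such that $(\theta^0+f,T')$ is $A^q$-admissible with stretch at least $e^A$. The new solution has Lipschitz constant at least $A$ at time $T'$.
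\end{prop}

\begin{proof}
We write $E$ for any quantity bounded by $\exp(A^C)$, where $C$ is absolute and independent of the parameters $R$ and $\lambda$ below.

\step{The old flow.}
We have $|M|\le A$ and $L\le e^A$, and $\theta(t)$ is constant on $B(e^{-2A})$. Lemma \ref{L:prop} gives $[\theta]_3+\|\nabla^2u\|_{L^\infty}\le e^{CA}$. Differentiate the identity $M=\int\nabla K(-z)(\theta(t,z)-\theta(t,0))\,dz$ in time, and integrate by parts. Since $|u|\le A|z|$, this gives
\[
|\dot M|\le CA\int_{|z|\ge e^{-2A}}\min(A|z|,e^A)\,|z|^{-3}\,dz\le CA^3 .
\]

\step{A stretched direction.}
Choose a unit vector $e$ and a time $t_*\le T$ with $|P(t_*)e|=L$, and put $\psi(t)=\log|P(t)e|$. Then $|\dot\psi|\le A$ and $|\ddot\psi|\le CA^3$. Also $\psi(t_*)-t_*/A\ge\frac34\log L$.

Let $t_c$ be the first time at which $\psi(t)-t/A=\frac12\log L$. Then $t_*-t_c\ge A^{-2}$ and $\dot\psi(t_c)\ge1/A$. So $\dot\psi\ge1/(2A)$ on $[t_c,T']$, where $T'=t_c+A^{-5}\le T$. Hence $\ell=e^{\psi-\psi(t_c)}$ satisfies \eqref{ell}, and
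\begin{equation}\label{cheap}
\ell(0)\le L^{-1/2}.
\end{equation}
Let $O(t)$ be the rotation that takes $e_1$ to the direction of $P(t)e$. In the coordinates $O^{\mathsf T}z$, the linear flow $Mz$ has the matrix $B=O^{\mathsf T}MO-O^{\mathsf T}\dot O$. This matrix has the form assumed in Section \ref{S:layer}. Let $\Theta$ and $\phi_s$ be given by Proposition \ref{P:layer} on $[0,T']$.

\step{Cutting off the layer.}
For $\zeta\in\R$, put
\[
\vartheta[\zeta]=\chi(\zeta/2)\Theta(y)+\phi_{\chi(\zeta)} .
\]
For each fixed $\zeta$ this solves \eqref{layer}, because either $\chi(\zeta/2)=1$ or $\chi(\zeta)=0$. Given a large $R$, let $F(t,z)$ be the value of $\vartheta[\zeta](t,z)$ at $\zeta=z_1/(\ell R)$. Then $F$ is even and is supported in $|z_1|\le8R$, $|z_2|\le E$.

Below, $\Rz\vartheta[\zeta]$ is computed for fixed $\zeta$ and then evaluated at $\zeta=z_1/(\ell R)$. By Proposition \ref{P:layer}(2),
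\[
|\Rz F-\Rz\vartheta[\zeta]|(z)\le E\int_{|z_2'|\le E}\frac{\min(|z-z'|/R,1)}{|z-z'|^2}\,dz'\le\frac{E\log R}{R}.
\]
The same argument applies to $\nabla\vartheta[\zeta]$. The extra term $(\ell R)^{-1}e_1\prt_\zeta\vartheta[\zeta]$ in $\nabla F$ contributes $E/R$. Thus
\begin{equation}\label{mod}
|\nabla F-\nabla\vartheta[\zeta]|+|\nabla\Rz F-\nabla\Rz\vartheta[\zeta]|\le\frac{E\log R}{R}.
\end{equation}
Moreover,
\[
\prt_tF+(Bz+\Rz F)\cdot\nabla F=\frac{B_{12}z_2+(\Rz F)_1}{\ell R}\,\prt_\zeta\vartheta[\zeta]+(\Rz F-\Rz\vartheta[\zeta])\cdot\nabla\vartheta[\zeta].
\]
The right side is $O(E\log R/R)$ and is supported in a set of area $ER$. Its $L^2$ norm is therefore at most $ER^{-1/3}$.

\step{An approximate solution.}
Let $\lambda=R^3$. The rescaled function $\theta^\lambda(t,z)=\lambda\theta(t,z/\lambda)$ solves $(SQG)$ with the same $N$ and the same $M$. Set
\[
\tilde F(t,z)=F(t,O(t)^{\mathsf T}z),\qquad Z=\theta^\lambda+\tilde F .
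\]
The residual $\prt_tZ+\Rz Z\cdot\nabla Z$ is the sum of the rotated residual of $F$ and two further terms:
\begin{itemize}
\item $(\Rz\theta^\lambda-Mz)\cdot\nabla\tilde F$. Since $|\Rz\theta^\lambda-Mz|\le E|z|^2/\lambda$, it has $L^2$ norm at most $ER^{5/2}/\lambda$.
\item $\Rz\tilde F\cdot\nabla\theta^\lambda$. It is supported in $|z|\ge\lambda e^{-2A}$, where $|\Rz\tilde F|\le ER|z|^{-2}$. So it has $L^2$ norm at most $ER/\lambda$.
\end{itemize}
The total is at most $ER^{-1/3}$ in $L^2$. Also $[Z]_3\le E$, and $N(Z)\le A^C$ for large $R$ by \eqref{mod}.

\step{The true solution.}
Let $\tilde\theta$ be the smooth solution with datum $Z(0)$. As long as it exists,
\[
\tfrac d{dt}\|\tilde\theta-Z\|_{L^2}\le\|\nabla Z\|_{L^\infty}\|\tilde\theta-Z\|_{L^2}+ER^{-1/3},
\]
and so $\|\tilde\theta-Z\|_{L^2}\le ER^{-1/3}$. As long as $N(\tilde\theta-Z)\le1$, Lemma \ref{L:prop} gives $[\tilde\theta]_3\le E$, and then \eqref{interp} gives $N(\tilde\theta-Z)\le ER^{-1/6}$.

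Take $R=\exp(A^{C'})$ with a large absolute constant $C'$, so that this bound and the right side of \eqref{mod} are at most $\delta/4$. By continuity, $\tilde\theta$ exists on $[0,T']$, and $N(\tilde\theta-Z)\le\delta/4$ there.

Undoing the scaling, we obtain a solution with datum $\theta^0+f$, where $f(z)=\lambda^{-1}\tilde F(0,\lambda z)$. The function $f$ is even, is supported in $B(ER/\lambda)$, and is constant on $B(1/(4\lambda))$. It satisfies $\|f\|_{L^\infty}\le E/\lambda$ and $\|f\|_{W^{3,\infty}}\le E\lambda^2$. By \eqref{cheap},
\[
\|\nabla f\|_{L^\infty}\le\ell(0)\|\Theta'\|_{L^\infty}+e^{-A}+E/R\le A^CL^{-1/2}.
\]
For large $q$ this gives the bounds on $f$ and the admissibility. The lower bound on the Lipschitz constant comes from Proposition \ref{P:layer}(3).

\step{The new stretch.}
Let $\tilde P$ be the matrix $P$ of the new solution. For a fixed vector $v_0$, the vector $v=O^{\mathsf T}\tilde Pv_0$ solves $\dot v=Qv$. Here $Q$ is trace-free and lies within $\delta/2$ of $B+\nabla\Rz\vartheta_1(t,0)$. On $[T'-a^{-2},T']$, Proposition \ref{P:layer}(4) gives $Q_{12}\ge\delta^{-2}/4$ and $Q_{21}\ge\delta/2$.

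Choose $v_0$ so that $v(T'-a^{-2})=(1,1)$. Then both components of $v$ stay positive, and
\[
\tfrac d{dt}(v_1v_2)=Q_{12}v_2^2+Q_{21}v_1^2\ge\tfrac12\delta^{-1/2}v_1v_2\ge\tfrac12a^4v_1v_2 .
\]
Hence $|\tilde P(T')\tilde P(T'-a^{-2})^{-1}|\ge e^{a^2/4}$. A $2\times2$ matrix of determinant one has the same norm as its inverse. So the new stretch is at least $e^{a^2/8}\ge e^A$.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[\textbf{Proof of Theorem \ref{T:blow}}]\

\step{The datum.}
Let $\theta^0_0$ be an even pair of narrow smooth positive bumps at $\pm e_1$. The matrix $\nabla K(e_1)$ is not antisymmetric, so neither is $\nabla\Rz\theta^0_0(0)$. Therefore, for small $T_0$, the stretch of $(\theta^0_0,T_0)$ exceeds $1$. The pair then satisfies the hypotheses of Proposition \ref{P:step} for every sufficiently large $A_0$.

Put $A_{m+1}=A_m^q$ and iterate the proposition. We obtain $A_m$-admissible pairs $(\theta^0_m,T_m)$ with $\theta^0_{m+1}=\theta^0_m+f_m$ and with solutions $\theta_m$. For $m\ge1$ the stretch is at least $e^{A_{m-1}}$, and so
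\[
\|\nabla f_m\|_{L^\infty}\le e^{-A_{m-1}/3},\qquad\|f_m\|_{W^{3,\infty}}\le e^{A_{m+1}},\qquad\|\nabla\theta_m(T_m)\|_{L^\infty}\ge A_{m-1}.
\]
Let $\theta^0=\theta^0_0+\sum_mf_m$. The series converges in $C^1$. The supports of the $f_m$ shrink to the origin, so $\theta^0$ is compactly supported and smooth away from the origin. Moreover, $\|\theta^0-\theta^0_m\|_{L^2}\le Ce^{-A_m^2}$.

Let $|x-x'|=e^{-2h}$. The terms $f_m$ with $A_{m+1}\le h$ contribute at most $Ce^{-h}$ to $|\nabla\theta^0(x)-\nabla\theta^0(x')|$. For the other terms we have $A_{m-1}>h^{1/q^2}$, and they contribute at most $C\exp(-\frac13h^{1/q^2})$. This proves \eqref{modulus} for any $\gamma<q^{-2}$. It follows that $b_j(\theta^0)\le C\exp(-cj^\gamma)$ for $j\ge0$, so $\theta^0\in X$.

\step{There is no Lipschitz solution.}
Suppose that $\theta\in L^\infty(0,1;W^{1,\infty}\cap L^2)$ is a weak solution with datum $\theta^0$. It is continuous in time with values in $L^2$, so the Lipschitz bound holds at every time. The difference $\eta=\theta-\theta_m$ satisfies
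\[
\prt_t\eta+\Rz\theta_m\cdot\nabla\eta+\Rz\eta\cdot\nabla\theta=0\quad\text{on }[0,T_m].
\]
Hence $\|\eta\|_{L^2}\le Ce^{-A_m^2}$, with $C$ independent of $m$. By Lemma \ref{L:prop}, $[\theta_m]_3\le e^{CA_m}$. Splitting $\theta_m$ at frequency $2^J\approx e^{A_m^2/4}$, we find
\[
\|\nabla\theta_m\|_{L^\infty}\le C\|\nabla\theta\|_{L^\infty}+C2^{2J}\|\eta\|_{L^2}+C2^{-2J}[\theta_m]_3\le C
\]
on $[0,T_m]$, uniformly in $m$. This contradicts $\|\nabla\theta_m(T_m)\|_{L^\infty}\ge A_{m-1}\to\infty$.

Finally, suppose that $T^*>1$. The solution of Theorem \ref{T:exist} is then Lipschitz and compactly supported on $[0,1]$. The difference $u-\Rz\theta$ is a continuous function of time alone, and a translation removes it. This produces a solution of the kind just excluded. Hence $T^*\le1$.
\end{proof}

\end{document}
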